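# Simple modules of polynomial growth over Lie algebras of vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be the Lie algebra of vector fields on a smooth affine variety, or more generally a Witt type algebra. We prove that a simple $\mathfrak g$-module has finite Gelfand–Kirillov dimension if and only if its annihilator is nonzero, if and only if it embeds in a simple module over a tensor power of an algebra of jet differential operators. No weight decomposition and no action of functions is assumed. We deduce a Bernstein inequality and show that the simple modules of minimal growth are submodules of tensor modules. We also classify simple cuspidal modules over nongraded Witt algebras with finitely generated grading group, and prove two conjectures of Pham on prime and primitive ideals.

## 1. Introduction

We work over $\mathbb C$. Let $A=\mathbb C[X]$ be a finitely generated commutative domain. A *Witt type algebra* is a nonzero Lie subalgebra and $A$-submodule $\mathfrak g\subset\operatorname{Der}A$ such that $0$ and $A$ are the only $\mathfrak g$-stable ideals of $A$. Put $U=U(\mathfrak g)$. There are two main families.

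1. $\mathfrak g=\operatorname{Vec}X$, for any smooth irreducible affine variety $X$ of positive dimension.
2. $\mathfrak g=\mathbb C[G]\mathfrak h$. Here $G\ne1$ is a connected commutative linear algebraic group, and the subspace $\mathfrak h\subset\operatorname{Lie}G$ lies in the Lie algebra of no proper closed subgroup. These are Xu's graded and nongraded Witt algebras [X] with finitely generated grading group. The algebra $\mathfrak g_n$ of [LZZ] has $G=(\mathbb C^\times\times\mathbb C)^n$ and $\mathfrak h=\operatorname{span}\{t_i\partial_{t_i}+\partial_{x_i}\}$.

### Previous results

Simple cuspidal modules were classified by Mathieu [M] and Martin–Piard [MP] for the Witt algebra, by Billig–Futorny [BF] for tori, by Xue–Lü [XL] for affine space, and by Liu–Zheng–Zhao [LZZ] for $\mathfrak g_n$. The papers [M, BF, GS] also treat unbounded finite multiplicities, and [GLLZ] treats modules finitely generated over the Cartan subalgebra.

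All these results prescribe the action of a distinguished commutative subalgebra, and a general variety provides no such subalgebra. The theory for general $X$ therefore assumes a compatible action of $A$ [BFN]. Under that assumption, Billig–Rocha [BR] proved a Bernstein inequality for affine space and described the simple modules of minimal growth.

For the Witt algebra, Iyudu–Sierra [IS] showed that proper quotients of $U$ have finite GK dimension. Petukhov [Pe], using Feigin–Kanel-Belov–Khoroshkin [FKK], showed that every nonzero ideal contains a discriminant ideal. Pham constructed a Dixmier map, and conjectured that it is surjective and that all prime ideals are completely prime [P1, Conjectures 8.6 and 8.7]. In [P2] he proved both statements for ideals containing the kernel of a one-point orbit homomorphism.

### New results

Let $I\subset A\otimes A$ be the ideal of the diagonal. The smash product $A\#U$ contains the $A\otimes A$-module $A\otimes\mathfrak g$. Define
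$$\mathcal D_s=(A\#U)\big/\big(I^{s+1}(A\otimes\mathfrak g)\big).$$
The homomorphism $\Phi:U\to\mathcal D_s^{\otimes k}$ sends $\xi\in\mathfrak g$ to the sum of its $k$ copies.

For $\mathfrak g=\operatorname{Vec}X$, the algebra $\mathcal D_0$ is the ring $D(X)$ of differential operators. Locally, $\mathcal D_s$ is its tensor product with the enveloping algebra of a finite-dimensional Lie algebra (Lemma 5.1).

**Theorem A.** *For a simple module $M$ over a Witt type algebra, the following are equivalent:*

* *(a) $\operatorname{GKdim}M<\infty$;*
* *(b) $\operatorname{Ann}_UM\neq0$;*
* *(c) $M$ is a $\mathfrak g$-submodule of a simple $\mathcal D_s^{\otimes k}$-module $P$, for some $k,s\ge0$.*

*In that case one can choose $P$ with $\operatorname{GKdim}P=\operatorname{GKdim}M$, and this number is an integer.*

A *chart* of a smooth $X$ is a principal open set $Y$ with $x_1,\dots,x_n\in A$ whose differentials form a basis of $\Omega^1(Y)$. Let $\partial_i$ be the dual vector fields. For a $D(Y)$-module $P$ and a $\mathfrak{gl}_n$-module $V$, the *tensor module* $T(P,V)=P\otimes V$ is defined by
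$$g\partial_j\longmapsto g\partial_j\otimes1+\sum_i\partial_i(g)\otimes E_{ij}.$$

**Theorem B.** *Let $\mathfrak g=\operatorname{Vec}X$ and $n=\dim X$.*

1. *Every module $M$ with $\mathfrak gM\ne0$ has $\operatorname{GKdim}M\ge n$.*
2. *The simple modules of GK dimension $n$ are exactly the nontrivial simple submodules of the modules $T(P,V)$, where $Y$ is a chart, $P$ is a simple holonomic $D(Y)$-module, and $V$ is simple and finite-dimensional.*

For affine space and tori one can take $Y=X$. The structure of their tensor modules is determined in [LLZ].

**Theorem C.** *Let $\mathfrak g=\operatorname{Vec}X$ for a smooth affine curve $X$.*

1. *Every prime ideal of $U$ is completely prime.*
2. *Every nonzero primitive ideal is the annihilator of a module induced from a character of $\mathfrak m_{p_1}^{m_1}\cdots\mathfrak m_{p_k}^{m_k}\mathfrak g$, for some distinct points $p_i\in X$.*

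The inducing subalgebra in our proof is the standard polarization of a local function. So for $X=\mathbb C$ and $X=\mathbb C^\times$, every nonzero primitive ideal is in the image of Pham's Dixmier map, and both conjectures hold.

For $\mathfrak g=\mathbb C[G]\mathfrak h$, define $T(P,V)$ by the same formula, using a basis $\partial_i$ of $\mathfrak h$. For $\lambda\in\mathfrak h^*$, let $A(\lambda)$ be $A$ with $d\in\mathfrak h$ acting as $d+\lambda(d)$. As in [LZZ], weight spaces are common eigenspaces of $\mathfrak h$. A module is *cuspidal* if it is locally $\mathfrak h$-finite and its weight spaces have bounded dimension.

**Theorem D.** *Let $M$ be a simple locally $\mathfrak h$-finite $\mathbb C[G]\mathfrak h$-module with finite-dimensional weight spaces. The following are equivalent: $M$ is cuspidal; $\operatorname{GKdim}M<\infty$; $M$ embeds in some $T(A(\lambda),V)$ with $V$ simple and finite-dimensional.*

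This contains the cuspidal classifications of [M, MP, BF, LZZ], with submodules in place of quotients. The proof uses none of them.

Theorem A also covers the simple Virasoro modules of finite GK dimension, since their central charge is zero (Proposition 5.2). Beyond minimal growth, Theorem A is a reduction to noetherian algebras; we do not list their simple modules.

The main new step is in §3. A dimension count gives identities that hold only in a finite range of degrees, and we promote them to an exact identity. In §4 we use that identity to build a $k$-point version of the $A$-cover of [BF].

## 2. Identities in $U$

### Degrees

Fix generators $a_1,\dots,a_\ell$ of $A$. Let $A_{\le r}$ be the span of monomials of degree at most $r$. Write $\mathfrak g=AE$ with $\dim E<\infty$, and put $\mathfrak g_{\le r}=A_{\le r-c}E$. We take $c\ge1$ so large that
$$\mathfrak g_{\le r}(A_{\le r'})\subset A_{\le r+r'},\qquad[\mathfrak g_{\le r},\mathfrak g_{\le r'}]\subset\mathfrak g_{\le r+r'}.$$
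Tensor products, $U$ and smash products are filtered by total degree. All filtered pieces are finite-dimensional. Constants $C$ may depend on these choices, on the number of tensor factors and on other explicitly fixed data, but never on $m$ or $R$.

The space $\mathfrak g^{\otimes k}$ is an $A^{\otimes k}$-module. Let $\mu:\mathfrak g^{\otimes k}\to U$ be multiplication. A superscript $(i)$ refers to the $i$th factor, and $\xi^\Sigma=\sum_i\xi^{(i)}$. Put
$$\mathsf L_{ij}=\operatorname{span}_\nu\{a_\nu^{(i)}-a_\nu^{(j)}\},\qquad\mathsf L_k=\prod_{1\le i<j\le k}\mathsf L_{ij},\qquad\mathsf L_1=\mathbb C.$$
The spaces $\mathsf L_{ij}$ and $\mathsf L_k$ generate ideals $I_{ij}$ and $\mathfrak d_k$ of $A^{\otimes k}$. The zero set of $\mathfrak d_k$ is the big diagonal of $X^k$. Define
$$\Theta_k(m,R)=\mathsf L_k^m\,(\mathfrak g^{\otimes k})_{\le R-m\binom k2},\qquad K_k(m,R)=\mu\big(\Theta_k(m,R)\big).$$
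These spaces decrease with $m$ and increase with $R$. Let $K_k(m)=\bigcup_RK_k(m,R)=\mu(\mathfrak d_k^m\mathfrak g^{\otimes k})$.

For $\xi\in\mathfrak g_{\le r}$, telescoping gives $\xi^\Sigma\mathsf L_{ij}\subset\mathsf L_{ij}(A^{\otimes k})_{\le r}$. Hence $[\xi,K_k(m,R)]\subset K_k(m,R+r)$, and
$$K_k(m,R)\,U_{\le r}\subset U\,K_k(m,R+r).\tag{2.1}$$
In particular, in any module $M$, both $K_k(m)M$ and the space of vectors killed by $K_k(m)$ are submodules.

### The bracket

Let $\beta:\mathfrak g^{\otimes2}\to\mathfrak g$ be the bracket, and let $\bar F$ be the restriction of $F\in A\otimes A$ to the diagonal. Then
$$\beta(F\,\eta\otimes\xi)=\bar F[\eta,\xi]+\overline{\eta^{(2)}F}\,\xi-\overline{\xi^{(1)}F}\,\eta.\tag{2.2}$$
Thus $\beta(F\omega)=\bar F\beta(\omega)$ for $\omega\in I\mathfrak g^{\otimes2}$, and $\beta$ kills $I^2\mathfrak g^{\otimes2}$. Consequently, on $I_{i,i+1}^2\mathfrak g^{\otimes k}$ the map $\mu$ is unchanged by swapping positions $i$ and $i+1$. We call this *locality*.

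For $a\in A$ and $\xi,\eta\in\mathfrak g$, put $h=\xi(a)$ and $\eta'=h\eta-\frac12\eta(a)\xi$. Then
$$\beta\big((a^{(2)}-a^{(1)})\,\eta'\otimes\xi\big)=\xi(a)\eta'+\eta'(a)\xi=h^2\eta.\tag{2.3}$$

**Lemma 2.1.** *Every $\eta\in\mathfrak g_{\le r}$ equals $\beta(\omega)$ for some $\omega\in I\mathfrak g^{\otimes2}$ of degree at most $r+C$. The Lie algebra $\mathfrak g$ is perfect and finitely generated, and the filtration $U_{\le R}$ computes GK dimensions.*

For $\operatorname{Vec}X$, finite generation is proved in [Bo].

*Proof.* The functions $\xi(a)$ span a nonzero $\mathfrak g$-stable ideal, so they have no common zero. By (2.3), $\beta(I\mathfrak g^{\otimes2})=\mathfrak g$. Choose preimages $\omega_\eta$ of the elements $\eta$ of a basis of $E$. The identity $fg\eta=\beta((f\otimes g)\omega_\eta)$ proves the first claim.

Splitting a monomial into two factors, the same identity gives $\mathfrak g_{\le r}\subset[\mathfrak g_{\le r-1},\mathfrak g_{\le r_0}]$ for a fixed $r_0$ and all $r>r_0$. So $W=\mathbb C+\mathfrak g_{\le r_0}$ satisfies $U_{\le R}\subset W^R\subset U_{\le r_0R}$. ∎

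Label the positions of $\mathfrak g^{\otimes2k}$ as $1,1',\dots,k,k'$. For a product $d=\prod_{i<j}(b_{ij}^{(i)}-b_{ij}^{(j)})$ with $b_{ij}\in A$, put
$$\hat d=\prod_{i<j}\ \prod_{p\in\{i,i'\},\,q\in\{j,j'\}}\big(b_{ij}^{(p)}-b_{ij}^{(q)}\big).$$
This function is invariant under each swap $s_i=(i\ i')$. It restricts to $d^4$ when each $i'$ is identified with $i$.

**Lemma 2.2.** *For $m\ge2$, we have $K_k(Cm,R)\subset K_k(m,R+C)\,K_k(m,R+C)$.*

*Proof.* The space $\mathsf L_k$ is spanned by finitely many products $d$ with $b_{ij}\in\{a_\nu\}$. For large $C$, the pigeonhole principle shows that $\Theta_k(Cm,R)$ lies in the span of the tensors $d^{4m}\theta$ with $\deg\theta\le R-4m\binom k2$.

By Lemma 2.1, $\theta=\beta^{\otimes k}(\omega)$ for some $\omega\in(I\mathfrak g^{\otimes2})^{\otimes k}$ of degree at most $\deg\theta+C$. Therefore
$$\mu(d^{4m}\theta)=\mu\Big(\hat d^{\,m}\prod_i(1-s_i)\,\omega\Big).$$
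By locality we may reorder the positions as $1,\dots,k,1',\dots,k'$. Since $d^m\otimes d^m$ divides $\hat d^{\,m}$, the claim follows. ∎

**Lemma 2.3 (division).** *Fix $k,r\ge1$. For $m\ge1$ and $F\in(A^{\otimes r})_{\le e}$ there are $G_\alpha\in A^{\otimes k}$ and $F_\alpha\in(A^{\otimes r})_{\le Cm}$ with the following property. For all $\theta\in\Theta_k(m+r,R)$ and $\eta\in(\mathfrak g^{\otimes r})_{\le R'}$,*
$$\mu(\theta)\mu(F\eta)\equiv\sum_\alpha\mu(G_\alpha\theta)\mu(F_\alpha\eta),\qquad\mu(F\eta)\mu(\theta)\equiv\sum_\alpha\mu(F_\alpha\eta)\mu(G_\alpha\theta)$$
*modulo $UK_{k+1}(m,R+R'+e)$.*

*Proof.* Let $y_{j\nu}$ and $z_{i\nu}$ be the copies of $a_\nu$ in $A^{\otimes k}$ and $A^{\otimes r}$. The polynomial $w_{i\nu}=\prod_{j=1}^k(z_{i\nu}-y_{j\nu})^{m+r}$ is homogeneous and monic in $z_{i\nu}$. Polynomial division gives
$$1\otimes F=\sum_\alpha G_\alpha\otimes F_\alpha+\sum_{i,\nu}Q_{i\nu}w_{i\nu},$$
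with $\deg F_\alpha\le r\ell k(m+r)$ and $\deg Q_{i\nu}\le e-k(m+r)$.

Consider an error term $Q_{i\nu}w_{i\nu}\,\theta\otimes\eta$, with the two blocks in either order. It is a sum of tensors of the following form, for various $R''$. The $k$ positions of $\theta$ and the $i$th position of $\eta$ carry an element of $\Theta_{k+1}(m+r,R'')$. The other $r-1$ positions carry vector fields of total degree at most $R+R'+e-R''$.

In $U$, move these other fields to the left, starting with the leftmost. A commutator applies $\operatorname{ad}\xi$ to one distinguished position. By the Leibniz rule, this maps $\Theta_{k+1}(m',R'')$ into $\Theta_{k+1}(m'-1,R''+\deg\xi)$. Each resulting term involves at most $r-1$ commutators, so it lies in $UK_{k+1}(m,R+R'+e)$. ∎

For $a\in A$ and $\xi\in\mathfrak g$, write $h=\xi(a)$ and
$$\Delta=\Delta_a=\prod_{i<j}(a^{(i)}-a^{(j)}),\qquad H=h^{\otimes k},\qquad\langle\zeta_1\otimes\dots\otimes\zeta_k\rangle_a=\zeta_1(a)\otimes\dots\otimes\zeta_k(a).$$
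For the Witt algebra, the operator in the next lemma appears in [FKK, Proposition 4.4]; see also [Pe, Lemma 5.2].

**Lemma 2.4.** *Fix $k,a,\xi$ and put $b=8k+4$. For each $\eta\in\mathfrak g^{\otimes k}$ there is $\Omega_\eta\in U$ of degree at most $\deg\eta+C$ with the following property. If $u=\mu(\theta)+u'$, where $\theta\in\mathfrak g^{\otimes k}$ is symmetric and $u'$ has PBW order less than $k$, then*
$$\operatorname{ad}(\Omega_\eta)u=\mu\big(\Delta^bH^2\langle\theta\rangle_a\,\eta\big).$$

*Proof.* For arbitrary vector fields $\eta,\xi,\zeta$, direct expansion gives
$$[a^2\eta,[\xi,\zeta]]-2[a\eta,[a\xi,\zeta]]+[\eta,[a^2\xi,\zeta]]=-2\zeta(a)\big(\xi(a)\eta+\eta(a)\xi\big).$$
Define $\tau:\mathfrak g\to\mathfrak g^{\otimes2}$ by $\tau(\eta)=-\frac12(a^{(1)}-a^{(2)})^2\,\eta'\otimes\xi$, with $\eta'$ as in (2.3). The right side above is $A$-bilinear in $\eta$ and $\xi$. Hence
$$\operatorname{ad}\big(\mu(F\tau(\eta))\big)\zeta=\bar Fh^2\zeta(a)\eta\qquad(F\in A\otimes A).\tag{2.4}$$
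For $\eta\in\mathfrak g^{\otimes k}$ put $\Omega_\eta=\frac1{k!}\mu\big(\hat\Delta^{2k+1}\tau^{\otimes k}(\eta)\big)$.

The action of $\Omega_\eta$ on $\mathfrak g^{\otimes j}$ is a sum over all assignments of its $2k$ positions to the $j$ factors. By (2.2), each bracket lowers the order of vanishing along the small diagonal by at most one. So an iteration of at most $2k$ brackets kills tensors vanishing to order $2k+1$ there. An assignment therefore contributes zero if two positions from different pairs act on the same factor.

For $j<k$ no assignment survives, so $u'$ is killed. For $j=k$, the surviving assignments are the $k!$ bijections from pairs to factors. By (2.4) and the symmetry of $\theta$, they give the $k!$ permutations of $\Delta^bH^2\langle\theta\rangle_a\eta$. By locality, these have the same image under $\mu$. ∎

## 3. From polynomial growth to an exact identity

Fix a vector $v\neq0$ in a module, and fix $k$. Define
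$$J(R)=\big\{F\in A^{\otimes k}:\ \mu\big(F(\mathfrak g^{\otimes k})_{\le R}\big)\,U_{\le R}\,v=0\big\}.$$
Clearly $(A^{\otimes k})_{\le r}J(R)\subset J(R-r)$. The identity
$$\mu\big(\zeta^\Sigma(F)\eta\big)=[\zeta,\mu(F\eta)]-\mu\big(F\,(\zeta\cdot\eta)\big)$$
shows that $\zeta^\Sigma J(R)\subset J(R-\deg\zeta)$.

Write $\prod_{j\ne i}(T-a^{(j)})=\sum_lc_lT^l$. Then $\sum_lc_l(a^l\zeta)^\Sigma=\prod_{j\neq i}(a^{(i)}-a^{(j)})\,\zeta^{(i)}$. Hence, for fixed $a$ and $\zeta$,
$$\Delta_a\,\zeta^{(i)}J(R)\subset J(R-C).\tag{3.1}$$

For the Witt algebra, the next statement is [Pe, Proposition 1.2].

**Proposition 3.1.** *Every nonzero ideal $\mathfrak a$ of $U$ contains some $K_k(m)$.*

*Proof.* Assume $\mathfrak a\neq U$, and take $v=1\in U/\mathfrak a$. Choose $0\ne u\in\mathfrak a$. Let $k$ be its PBW order and $\theta$ its symmetric leading tensor.

The map $\zeta\mapsto(\zeta(a_\nu))_\nu$ is injective. So some contraction of $\theta$ with $da_{\nu_1}\otimes\dots\otimes da_{\nu_k}$ is nonzero at a tuple of distinct points $p_i$. Choose $a$ with $a\equiv a_{\nu_i}\pmod{\mathfrak m_{p_i}^2}$ for all $i$. Then $\langle\theta\rangle_a\ne0$, and there is $\xi$ with $\xi(a)\neq0$. By Lemma 2.4, the ideal $J=\bigcap_RJ(R)$ is nonzero.

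By (3.1), the saturation of $J$ with respect to any $\Delta_{a'}$ is stable under every $\zeta^{(i)}$. A nonzero ideal with this stability is the unit ideal. Indeed, suppose it had a zero. Fixing all coordinates but one would give a proper $\mathfrak g$-stable ideal of $A$, which must be $0$. So each coordinate of the zero could be moved freely, and the ideal would vanish on $X^k$.

Thus $J$ contains a power of each $\Delta_{a'}$. By the Nullstellensatz it contains a power of $\mathfrak d_k$. ∎

Call a vector $w$ *almost $k$-null* if, for every $\lambda>0$, we have $K_k(m,\lambda m)w=0$ for all sufficiently large $m$.

**Proposition 3.2.** *If $\dim U_{\le R}v\le R^d$ for all large $R$, then $v$ is almost $k$-null for every $k>2d$.*

*Proof.* Fix $\gamma$ with $2d/k<\gamma<1$, and put $N=\lceil R^\gamma\rceil$. Fix $a$ and $\xi$, and put $g=\Delta H$.

We begin with a count in the spirit of Joseph's proof of Bernstein's inequality. For a symmetric polynomial $p$ in $k$ variables of degree at most $N$, put
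$$u_p=\mu\big(p(a^{(1)},\dots,a^{(k)})\,\xi^{\otimes k}\big).$$
This element has degree $O(N)$, so for large $R$ it maps $U_{\le2R}v$ into $U_{\le3R}v$. The space of linear maps between these spaces has dimension $O(R^{2d})$. The space of polynomials has dimension at least a positive constant times $R^{k\gamma}$. So for large $R$ there is $p\neq0$ with
$$u_p\,U_{\le2R}\,v=0.\tag{3.2}$$

We have $\operatorname{ad}(\Omega)u_p\in Uu_pU_{\le\deg\Omega}$ for every $\Omega\in U$. Lemma 2.4 therefore gives $\Delta^bH^3p\in J(R-C)$. After enlarging $C$, we get $g^bp\in J(R-C)$.

For any polynomial $q$ in the $a^{(i)}$ and any $j\ge0$,
$$g\,\Delta\xi^{(i)}(g^jq)-j\,\Delta\xi^{(i)}(g)\,g^jq=g^{j+1}\Delta h^{(i)}\partial_iq.$$
So by (3.1), $g^jq\in J(R')$ implies $g^{j+2}\partial_iq\in J(R'-C)$, with $C$ independent of $j$ and $q$. Some derivative of $p$ of order at most $N$ is a nonzero constant. Therefore
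$$g^{b+2N}\in J(R-O(N)).$$

At any tuple of distinct points, some choice of $(a,\xi)$ has $g\neq0$, by the Chinese remainder theorem. So finitely many such functions $g_1,\dots,g_t$ generate an ideal containing $\mathsf L_k^e$, for some fixed $e$. Put $m(R)=et(b+2N)=O(R^\gamma)$. For large $R$,
$$\mathsf L_k^{m(R)}\subset\sum_jg_j^{b+2N}(A^{\otimes k})_{\le O(N)}\subset J(R/2).$$
Hence $K_k(m(R),R/2)v=0$. Given $\lambda$ and a large $m$, take $R=2\lambda m$. Then $m(R)\le m$, which proves the claim. ∎

**Proposition 3.3.** *If a module has a nonzero almost $j$-null vector for some $j$, then it has a nonzero vector killed by $K_{j'}(m)$ for some $j'$ and $m$.*

*Proof.* Let $k\ge0$ be minimal such that there is an almost $(k+1)$-null vector $w\ne0$. If $k=0$, then $\mathfrak gw=0$ and we are done. Suppose that $k\geq1$ and that $K_{k+1}(m)w\neq0$ for all $m$. We construct a nonzero almost $k$-null vector, contradicting minimality.

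The space $\Theta_r(m_0,R)$ is spanned by tensors $F\eta$ with $\eta\in\mathsf L_r^{m_0}E^{\otimes r}$ and $\deg F\le R-m_0\binom r2-rc$. Applying Lemma 2.3 to them gives, for $r\in\{k,k+1\}$ and any vector $y$,
$$\left.\begin{aligned}K_{k+1}(m,2R)\,y&=0\\K_r\big(m_0,C(m+m_0)\big)\,y&=0\end{aligned}\right\}\ \Longrightarrow\ K_k(Cm,R)\,K_r(m_0,R)\,y=0.\tag{3.3}$$
Fix an integer $C\ge2$ for which (3.3) and Lemma 2.2 hold. Put $L=16C^3$.

*Step 1: the new vector.* Choose $m_0\ge2$ such that $K_{k+1}(m,Lm)w=0$ for all $m\ge m_0$. Let $R_0$ be the least integer with $K_{k+1}(m_0,R_0)w\neq0$, and pick a nonzero $x\in K_{k+1}(m_0,R_0)w$.

Since $R_0>Lm_0$, the integer $m_1=\lfloor R_0/(3C)\rfloor$ satisfies
$$m_1\ge m_0,\qquad C(m_1+m_0)<R_0\le6Cm_1.$$
Apply (3.3) with $y=w$, $r=k+1$, $m=m_1$ and $R=Lm_1/2$. Its second hypothesis holds by the minimality of $R_0$. We obtain
$$K_k(Cm_1,Lm_1/2)\,x=0.\tag{3.4}$$

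*Step 2: passing to a larger scale.* Let $m\ge m_1$ and $\lambda\ge L$. We claim that
$$\left.\begin{aligned}K_{k+1}(m,\lambda m)\,w&=0\\K_k(m,2Cm)\,x&=0\end{aligned}\right\}\ \Longrightarrow\ K_k(C^2m,\lambda m/8)\,x=0.\tag{3.5}$$
We have $x\in U_{\le R_0}w$ and $R_0\le\lambda m/2$. So (2.1) gives $K_{k+1}(m,\lambda m/2)x=0$. Apply (3.3) to $x$, with $r=k$, both multiplicities equal to $m$, and $R=\lambda m/4$. It gives $K_k(Cm,R)K_k(m,R)x=0$, hence $K_k(Cm,R)^2x=0$. By Lemma 2.2, $K_k(C^2m,R-C)x=0$. Since $R-C\ge\lambda m/8$, this proves (3.5).

*Step 3: iteration.* Put $n_i=C^{2i+1}m_1$. By (3.4), $K_k(n_0,2Cn_0)x=0$. By (3.5) with $\lambda=L$ and induction, $K_k(n_i,2Cn_i)x=0$ for all $i$.

Now fix any $\lambda\ge L$. The first hypothesis of (3.5) holds at $m=n_i$ for all large $i$. So $K_k(n_{i+1},\lambda n_i/8)x=0$ for large $i$. For $n_{i+1}\le m<n_{i+2}$, this implies $K_k(m,\lambda m/(8C^4))x=0$. As $\lambda$ is arbitrary, $x$ is almost $k$-null. ∎

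## 4. The $k$-point cover and the proof of Theorem A

For a principal open set $Y=\{f\neq0\}$, define $\mathcal D_s(Y)$ like $\mathcal D_s$, using $A_f\#U$. It is generated by $A_f$ and the finitely generated $A_f$-module
$$\mathcal J=(A_f\otimes\mathfrak g)/I^{s+1}(A_f\otimes\mathfrak g).$$
We have $[\mathcal J,\mathcal J]\subset\mathcal J$ and $[\mathcal J,A_f]\subset A_f$. Give generators of $A_f$ degree one, and generators of $\mathcal J$ a common large degree. The associated graded algebra is then commutative and finitely generated. So $\mathcal D_s(Y)^{\otimes k}$ is noetherian, and its nonzero finitely generated modules have finite integer GK dimension.

Let $k,m\geq1$, and let $M$ be a module satisfying
$$K_{k+1}(m)M=0,\quad\text{and no nonzero vector of $M$ is killed by any }K_k(m').\tag{4.1}$$
Put $B=A^{\otimes k}$ and $S=B\#U$, where $\mathfrak g$ acts on $B$ diagonally. The space $\operatorname{Hom}_{\mathbb C}(\mathfrak g^{\otimes k},M)$ is an $S$-module under
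$$(F\phi)(\theta)=\phi(F\theta),\qquad(\xi\phi)(\theta)=\xi\,\phi(\theta)-\phi(\xi\cdot\theta).$$
The formula $\iota(v)(\theta)=\mu(\theta)v$ defines a $\mathfrak g$-homomorphism from $M$ into it. For $0\neq\delta\in\mathfrak d_k$, put
$$M'=K_k(m+k)M,\qquad\widetilde M=B\,\iota(M'),\qquad N_\delta=\widetilde M[\delta^{-1}].$$

By (4.1), no power of $\mathfrak d_k$ kills $\iota(v)$ when $v\ne0$. So whenever $\delta_1,\dots,\delta_t\in\mathfrak d_k$ have the big diagonal as their common zero set,
$$M'\hookrightarrow N_{\delta_1}\oplus\dots\oplus N_{\delta_t}.\tag{4.2}$$

**Proposition 4.1.** *Suppose that $f^{\otimes k}$ divides $\delta$, and put $\mathcal R=\mathcal D_{m-1}(Y)^{\otimes k}$. Then the action of $U$ on $N_\delta$ extends along $\Phi$ to $\mathcal R$, and*
$$\operatorname{GKdim}_{\mathcal R}N_\delta\le\operatorname{GKdim}_UM,\qquad\operatorname{GKdim}(\mathcal R/\operatorname{Ann}N_\delta)\le\operatorname{GKdim}(U/\operatorname{Ann}M).$$

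*Proof. The action.* Label the last factor of $B_\delta\otimes A$ by $0$. The ideals $I_{i0}$, $1\le i\le k$, are pairwise comaximal, because $\delta$ is invertible. For $e=\sum F_\alpha\otimes g_\alpha\in B_\delta\otimes A$, write $e\xi=\sum F_\alpha\cdot(g_\alpha\xi)\in B_\delta\#U$.

Let $e|_i\in B_\delta$ be the residue of $e$ modulo $I_{i0}$, and put $\partial_{e,\xi}=\sum_ie|_i\,\xi^{(i)}$. Then $[e\xi,F]=\partial_{e,\xi}F$ for $F\in B_\delta$, and
$$[e\xi,e'\eta]=ee'[\xi,\eta]+\big(\partial_{e,\xi}e'+e\,\xi^{(0)}e'\big)\eta-\big(\partial_{e',\eta}e+e'\eta^{(0)}e\big)\xi.\tag{4.3}$$

Let $\mathcal I=\prod_iI_{i0}^m=\bigcap_iI_{i0}^m$. For $e\in B\otimes A$ we have
$$(e\xi\cdot\iota(v))(\theta)=\mu(e\,\theta\otimes\xi)\,v.$$
If $e$ belongs to the ideal $\delta^m\prod_iI_{i0}^m$ of $B\otimes A$, this vanishes by (4.1). Hence, for $e\in\mathcal I$, the element $e\xi$ kills the image of $M'$ in $N_\delta$. It also commutes with $B_\delta$, so it kills $N_\delta$.

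Choose $e_i$ congruent to $1$ modulo $I_{i0}^{m+1}$ and to $0$ modulo $I_{j0}^{m+1}$ for $j\ne i$. Modulo $\mathcal I$, the $e_i$ are orthogonal idempotents with sum $1$. Moreover, every derivation maps $e_i$ into $\mathcal I$.

Let $\rho_i(\xi)$ be the action of $e_i\xi$ on $N_\delta$. By (4.3), the $\rho_i$ are commuting representations of $\mathfrak g$. Their sum is the given action, and $[\rho_i(\xi),F]=\xi^{(i)}F$. Since $e_iI_{i0}^m\subset\mathcal I$, the representation $\rho_i$ and the $i$th copy of $A_f$ satisfy the relations of $\mathcal D_{m-1}(Y)$. This defines the action of $\mathcal R$.

*Two finiteness statements.* Use Lemma 2.3 with $r=k$. Let $b$ bound the degrees of the $F_\alpha$, and put $Z=B_{\le b}E^{\otimes k}$. We claim:

* (i) restriction $B\iota(M)\to\operatorname{Hom}(Z,M)$ is injective;
* (ii) $\widetilde M\subset B_{\le b}\,\iota(M)$.

Let $\theta\in\mathfrak d_k^{m+k}\mathfrak g^{\otimes k}$ and $F\in B$. For $\phi\in B\iota(M)$ and $\eta\in E^{\otimes k}$, the first congruence of Lemma 2.3 gives
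$$\mu(\theta)\,\phi(F\eta)=\sum_\alpha\mu(G_\alpha\theta)\,\phi(F_\alpha\eta).$$
If $\phi|_Z=0$, then $K_k(m+k)$ kills every value of $\phi$. So $\phi=0$ by (4.1), proving (i). The second congruence gives $F\iota(\mu(\theta)v)=\sum_\alpha F_\alpha\,\iota(\mu(G_\alpha\theta)v)$, proving (ii).

*Growth.* For $t\in S_{\le R}$, $F\in B_{\le b}$ and $\theta\in Z$, the operator $v\mapsto(tF\iota(v))(\theta)$ on $M$ is given by an element of $U_{\le R+R_1}$, with $R_1$ fixed. By (i),
$$\dim S_{\le R}\,\iota(v)\le\dim Z\cdot\dim U_{\le R+R_1}v.$$
By (i) and (ii), these operators determine the action of $t$ on $\widetilde M$. So the image of $S_{\le R}$ in $\operatorname{End}\widetilde M$ has dimension at most a fixed multiple of the dimension of the image of $U_{\le R+R_1}$ in $\operatorname{End}M$.

An element of $S$ that kills $\widetilde M$ also kills $N_\delta$, because $\operatorname{ad}\delta$ is locally nilpotent and preserves $\operatorname{Ann}\widetilde M$.

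Finally, the generators of $\mathcal R$ act by fixed elements of $B_\delta+B_\delta\mathfrak g$, and
$$\xi\delta^{-j}=\delta^{-j-1}\big(\delta\xi-j\,\xi^\Sigma(\delta)\big).$$
So words of length at most $R$ in these generators act by elements of $\delta^{-C_1R}S_{\le C_2R}$, for fixed $C_1,C_2$. The same holds after right multiplication by a fixed element of $B_\delta$. Both inequalities follow. ∎

**Proof of Theorem A.** Assume (c). Since $\mathcal D_s^{\otimes k}$ has finite GK dimension, (a) holds. The algebra $U$ has infinite GK dimension by PBW, so $\ker\Phi\ne0$ and (b) holds.

Assume (a) or (b). By Propositions 3.1–3.3 and simplicity, $K_{k+1}(m)M=0$ for some $k\ge0$ and $m\ge2$. Take $k$ minimal. If $k=0$, then $M$ is trivial and (c) holds. Otherwise (4.1) holds and $M'=M$.

By (4.2), $M$ embeds in some $N_\delta$. Apply Proposition 4.1 with $Y=X$. The $\mathcal R$-submodule generated by $M$ is cyclic, so it has a simple quotient $P$. The map $M\to P$ is nonzero, hence injective. This gives $\operatorname{GKdim}M\le\operatorname{GKdim}P$, and Proposition 4.1 gives the reverse inequality. ∎

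**Remark 4.2.** Let $\mathfrak g=\operatorname{Vec}X$. Every finite subset of $X$ lies in a chart. So in (4.2) we can take each $\delta_j$ divisible by $f_j^{\otimes k}$, where $\{f_j\neq0\}$ is a chart. The proof then embeds $M$ in a simple module $P$ over $\mathcal R=\mathcal D_s(Y)^{\otimes k}$, with $Y$ a chart. Both bounds of Proposition 4.1 hold for $P$.

## 5. Applications

The following decompositions are versions of those in [BIN, XL, BI, LZZ].

**Lemma 5.1.** *Let $s\ge1$.*

1. *If $\mathfrak g=\operatorname{Vec}X$ and $Y$ is a chart, then $\mathcal D_s(Y)\cong D(Y)\otimes U(\mathfrak l)$. Here $\mathfrak l$ is the Lie algebra of $s$-jets of vector fields vanishing at $0\in\mathbb C^n$, and*
$$g\partial_j\longmapsto g\partial_j\otimes1+\sum_{1\le|\alpha|\le s}\frac{\partial^\alpha g}{\alpha!}\otimes y^\alpha\partial_{y_j}.$$
2. *If $\mathfrak g=\mathbb C[G]\mathfrak h$, then $\mathcal D_s\cong(A\#U(\mathfrak h))\otimes U(\mathfrak l)$. Here $\mathfrak l=\mathfrak m\mathfrak h/\mathfrak m^{s+1}\mathfrak h$, with $\mathfrak m$ the ideal of $1\in G$.*

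*In both cases every finite-dimensional simple $\mathfrak l$-module $V$ factors through $\mathfrak{gl}_n$, and $\mathfrak g$ acts on $P\otimes V$ as on $T(P,V)$.*

*Proof.* The algebra in question is the enveloping algebra of the Lie–Rinehart algebra $\mathcal J$, whose bracket is (4.3) with $k=1$. Since $1\otimes f$ is invertible modulo $I^{s+1}$, the $\partial_i$ belong to $\mathcal J$.

In case 1, consider the polynomials $e$ without constant term in $y_i=x_i^{(0)}-x_i^{(1)}$. In case 2, consider the functions $e=g(p_0p_1^{-1})$ with $g\in\mathfrak m$. These functions vanish on the diagonal and are killed by every $\partial_i^{(0)}+\partial_i^{(1)}$. By (4.3), the elements $e\partial_j$ span a copy of $\mathfrak l$ commuting with $A_f$ and with the $\partial_i$. Taylor expansion gives $\mathcal J=\bigoplus_iA_f\partial_i\oplus(A_f\otimes\mathfrak l)$. This proves both isomorphisms and the formula.

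In case 2, choose formal coordinates $y,z$ at $1$ with $\mathfrak h=\operatorname{span}\{\partial_{y_i}\}$. In case 1 there are no variables $z$. Then $\mathfrak l$ has basis $y^\alpha z^\gamma\partial_{y_j}$, with $1\le|\alpha|+|\gamma|\le s$. The basis elements other than the $y_i\partial_{y_j}$ span a solvable ideal $\mathfrak n$ with quotient $\mathfrak{gl}_n$.

We have $\mathfrak n\subset[\mathfrak l,\mathfrak l]$. For $|\alpha|\neq1$, bracket with $\sum y_i\partial_{y_i}$. For $|\alpha|=1$ and $\gamma\ne0$, use $[z^\gamma\partial_{y_i},y_i^2\partial_{y_j}]=2z^\gamma y_i\partial_{y_j}$. A solvable ideal acts on $V$ by scalars, and commutators have trace zero. So $\mathfrak nV=0$, and the first-order Taylor term gives the action on $T(P,V)$. ∎

### Proof of Theorem B

(1) Suppose $\mathfrak gv\neq0$. By Lemma 2.1, the module $M_1=U\mathfrak gv$ is finitely generated and satisfies $\mathfrak gM_1=M_1$. It therefore has a nontrivial simple quotient. So we may assume that $M$ is simple, nontrivial and of finite GK dimension.

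By Remark 4.2, $M$ embeds in a simple $D(Y^k)\otimes U(\mathfrak l^k)$-module $P'$ of the same GK dimension, with $k\ge1$. Bernstein's inequality for $D(Y^k)$ gives $\operatorname{GKdim}M\ge kn$.

(2) If $M$ is simple of GK dimension $n$, then $k=1$. Every cyclic $D(Y)$-submodule of $P'$ is holonomic, hence of finite length. So $P'$ contains a simple holonomic submodule $P$, and is a sum of copies of it. Since $\operatorname{End}P=\mathbb C$, we get $P'\cong P\otimes V$ for a simple $\mathfrak l$-module $V$.

If $V$ were infinite-dimensional, it would grow at least linearly, and then $\operatorname{GKdim}P'\ge n+1$. So $V$ is finite-dimensional, and $P'=T(P,V)$ by Lemma 5.1. This last step is as in [BR].

Conversely, every submodule of such a $T(P,V)$ has GK dimension at most $n$. By (1), equality holds for nontrivial submodules. ∎

### Proof of Theorem C

Here $\mathfrak l=\operatorname{span}\{y^j\partial_y:1\le j\le s\}$ is solvable. We use three classical facts about a finite-dimensional solvable Lie algebra $\mathfrak s$ [D, 3.7.2, 4.5.7, §6.1].

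* Prime ideals of $U(\mathfrak s)$ are completely prime.
* A prime $Q$ is primitive if the center of $\operatorname{Fract}(U(\mathfrak s)/Q)$ is $\mathbb C$.
* For each primitive $Q$ there is $\chi\in\mathfrak s^*$ such that $Q$ is the annihilator of the module obtained by twisted induction from any polarization of $\chi$.

(1) Since $U$ is a domain, consider a prime $\mathfrak p\ne0$. By Proposition 3.1, there is a least $k\ge0$ with $K_{k+1}(m)\subset\mathfrak p$ for some $m\geq2$. If $k=0$, then $\mathfrak p$ is the augmentation ideal, and both assertions hold.

Let $k\ge1$. Every nonzero submodule of $M=U/\mathfrak p$ has annihilator $\mathfrak p$. So (4.1) holds, and $\operatorname{Ann}M'=\mathfrak p$. Use (4.2) with charts. The algebras acting on the $N_{\delta_j}$ are noetherian, so each $\operatorname{Ann}N_{\delta_j}$ contains a product of primes that contain it. The product of the inverse images in $U$ of all these primes kills $M'$. Hence one of them, a prime $\mathfrak q$ of some $\mathcal R=D(Y^k)\otimes U(\mathfrak l^k)$, satisfies
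$$\Phi^{-1}(\mathfrak q)\subset\mathfrak p,\qquad\operatorname{GKdim}\mathcal R/\mathfrak q\le\operatorname{GKdim}U/\mathfrak p.\tag{5.1}$$

The algebra $D(Y^k)$ is simple with center $\mathbb C$. So $\mathfrak q=D(Y^k)\otimes Q$ with $Q$ prime, hence completely prime. The order filtration on $\mathcal R/\mathfrak q$ has associated graded algebra $\mathbb C[T^*Y^k]\otimes U(\mathfrak l^k)/Q$. This is a domain, as one sees by evaluating at points of $T^*Y^k$.

Thus $U/\Phi^{-1}(\mathfrak q)$ is a domain, and its GK dimension is finite and at most that of $U/\mathfrak p$. A proper quotient of such a domain has smaller GK dimension [KL, Proposition 3.15]. Hence $\mathfrak p=\Phi^{-1}(\mathfrak q)$, which proves (1).

(2) Let $\mathfrak p\neq0$ be the annihilator of a nontrivial simple module. Take $P$ from Remark 4.2 and put $\mathfrak q=\operatorname{Ann}P$. Then (5.1) holds, so again $\mathfrak p=\Phi^{-1}(D(Y^k)\otimes Q)$.

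The center of $\operatorname{Fract}(U(\mathfrak l^k)/Q)$ lies in the center of $\operatorname{Fract}(\mathcal R/\mathfrak q)$. The latter embeds in $\operatorname{End}P=\mathbb C$ by [D, 4.1.6]. So $Q$ is primitive.

For $\chi\in\mathfrak l^*$, let $r$ be the largest $j$ with $\chi(y^j\partial_y)\ne0$, or $r=0$ if $\chi=0$. Put $m(\chi)=\lfloor r/2\rfloor+1$. Since $[y^i\partial_y,y^j\partial_y]=(j-i)y^{i+j-1}\partial_y$, the elements with $j\ge m(\chi)$ span a polarization of $\chi$. It is either $\mathfrak l$ or contained in the nilradical, so the twist in twisted induction vanishes. Let $V_\chi$ be the induced module.

Let $\epsilon$ be the character of $\mathfrak l$ with $\epsilon(y\partial_y)=1$. Twisting by a character permutes the primitive ideals. So $Q=\operatorname{Ann}\bigotimes_i(V_{\chi_i}\otimes\epsilon)$ for some $\chi_1,\dots,\chi_k$.

Choose distinct points $p_i\in Y$, and put $P_i=D(Y)/D(Y)\mathfrak m_{p_i}$. The $\mathcal R$-module $\bigotimes_i(P_i\otimes V_{\chi_i}\otimes\epsilon)$ has annihilator $D(Y^k)\otimes Q$. Its annihilator in $U$ is therefore $\mathfrak p$.

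A field $g\partial$ vanishing at $p_i$ acts on $1\in P_i$ by $-g'(p_i)$, which cancels $\epsilon$. By Lemma 5.1 and PBW,
$$P_i\otimes V_{\chi_i}\otimes\epsilon\cong\operatorname{Ind}_{\mathfrak m_{p_i}\mathfrak g}^{\mathfrak g}V_{\chi_i}\cong\operatorname{Ind}_{\mathfrak b_i}^{\mathfrak g}\chi_i,\qquad\mathfrak b_i=\mathfrak m_{p_i}^{m(\chi_i)}\mathfrak g.$$
Finally, $\mathfrak g/\bigcap_i\mathfrak b_i=\bigoplus_i\mathfrak g/\mathfrak b_i$. So PBW identifies the tensor product of these modules with $\operatorname{Ind}_{\bigcap\mathfrak b_i}^{\mathfrak g}\sum_i\chi_i$. ∎

### Proof of Theorem D

Write $A=\mathbb C[t_i^{\pm1},x_j]$, and use these generators together with $E=\mathfrak h$. Put $n=\dim\mathfrak h$. The weight spaces of $A(\lambda)$ have dimension at most one, so submodules of $T(A(\lambda),V)$ are cuspidal.

Suppose $M$ is cuspidal, and let $v$ be a nonzero weight vector. The space $U_{\le R}v$ has polynomially many generalized weights $\nu$. Its $\nu$-component is killed by any product of $R+1$ operators $d-\nu(d)$ with $d\in\mathfrak h$. That component therefore has dimension at most $\binom{R+n}n\dim M_\nu$. So $\operatorname{GKdim}M<\infty$.

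Now suppose $\operatorname{GKdim}M<\infty$. The trivial module embeds in $A$, so assume $M$ is nontrivial and take $k\ge1$ as in §4. The ideal $\mathfrak d_k$ is generated by products of functions $g(p_ip_j^{-1})$ with $g\in\mathfrak m$. So $M$ embeds in $N=N_\delta$ for some $\delta$ commuting with $\mathfrak h$. If $k=1$, take $\delta=1$.

The space $Z$ in the proof of Proposition 4.1 is finite-dimensional and $\mathfrak h$-stable. By statement (i) there, $\widetilde M$ has finite-dimensional weight spaces. If $\lambda$ is a weight of $M$, the weight space $N_\lambda=\widetilde M_\lambda[\delta^{-1}]$ is therefore nonzero and finite-dimensional.

Suppose $k\ge2$. Let $g\in A$ act on $N_\lambda$ as $g(p_1p_2^{-1})$. The operators $\rho_1(d)$, $d\in\mathfrak h$, also preserve $N_\lambda$. So the annihilator of $N_\lambda$ in $A$ is a nonzero proper $\mathfrak h$-stable ideal, which is impossible. Hence $k=1$.

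Thus $P$ is a simple module over $(A\#U(\mathfrak h))\otimes U(\mathfrak l)$. For $0\ne v\in M_\lambda$, the space $U(\mathfrak l)\iota(v)\subset N_\lambda$ is finite-dimensional. Its image in $P$ contains a simple $\mathfrak l$-module $V$ consisting of vectors of weight $\lambda$. This gives a nonzero homomorphism $A(\lambda)\otimes V\to P$ between simple modules. By Lemma 5.1, $P\cong T(A(\lambda),V)$. ∎

### The Virasoro algebra

Pham and Tan [PT] proved that the central quotients of $U(\mathrm{Vir})$ at nonzero central charge are simple. They use the fact that the cocycle breaks an identity of the adjoint action. We combine that idea with our degree bounds.

**Proposition 5.2.** *A nonzero Virasoro module on which the central element $z$ acts by a nonzero scalar has infinite GK dimension.*

*Proof.* Write $\mathrm{Vir}=\mathfrak g\oplus\mathbb Cz$, where $\mathfrak g=\mathbb C[t^{\pm1}]\partial$ and the cocycle is $\operatorname{Res}(f'''g)$. Give $z$ degree one, and define $\mu$ using this splitting. Suppose some $v\ne0$ generates a module of polynomial growth. The count leading to (3.2), with $a=t$ and $\xi=\partial$, gives $p\neq0$ of degree at most $N=o(R)$ with $u_pU_{\le2R}v=0$.

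For $F\in A\otimes A$, direct computation in $\mathrm{Vir}$ gives
$$\operatorname{ad}\Big(\mu\big(F\,(t^{(1)}-t^{(2)})^4\,\partial\otimes\partial\big)\Big)(g\partial)=24\operatorname{Res}(\bar Fg)\,z.$$
For a Laurent monomial $F$ in $t^{(1)},\dots,t^{(k)}$, put
$$\Omega=\mu\Big(F\,\hat\Delta^{2k+3}\prod_i(t^{(i)}-t^{(i')})^4\,\partial^{\otimes2k}\Big).$$
The cocycle kills $I^4\mathfrak g^{\otimes2}$. So, as in Lemma 2.4, only bijections from pairs to factors contribute to $\operatorname{ad}(\Omega)u_p$. Hence
$$\operatorname{ad}(\Omega)u_p=k!\,24^k\operatorname{Res}\big(F\Delta^{8k+12}p\big)\,z^k,$$
where the residue is taken in all $k$ variables. Some $F$ of degree $O(N)$ makes this residue nonzero. For large $R$ the left side kills $v$, a contradiction. ∎
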